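\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\F}{\mathbb F}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\VAL}{\operatorname{VAL}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\VNI}{V^{\mathrm{NI}}}
\newcommand{\VFI}{V^{\mathrm{FI}}}
\newcommand{\gEA}{\gamma_{\mathrm{EA}}}
\newcommand{\eA}{\mathsf A}
\newcommand{\eB}{\mathsf B}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title{On the Complexity of Processing Linear Signals}
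\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether Bayesian choice becomes easier when the signal is a linear function of the state and of independent binary shocks. Up to quasi-polynomial running time, it does not. Beating the no-information payoff by any fixed margin on all linear experiments is equivalent to acting almost optimally on every experiment generated by a circuit of polylogarithmic depth. Both tasks are equivalent to inverting all such circuits, and to decoding arbitrary binary linear codes from independent random errors. In particular, a decision maker who can profit from every linear signal can factor integers, and so can a decoder that works only on typical noise. The proof is an unconditional reduction that builds nonlinear hidden computation out of noisy parities. The noise rate tends to zero, but more slowly than any inverse power of the signal length.

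\vspace{1ex}
\noindent\textbf{Keywords:} Bayesian decision theory, computational complexity, linear signals, one-way functions, decoding
\end{abstract}

\section{Introduction}

Applied models of information usually describe a signal as the state plus noise. The noise comes from independent sources, and it enters linearly. \citet{Liu2026} shows that a computationally bounded decision maker cannot, in general, obtain a better ex ante guarantee than by ignoring her signal. His hard experiments, however, contain arbitrary circuits, and he asks which restrictions on the signal-generating process restore tractability. The first restriction to examine is the one that applied work already imposes: are linear signals with independent noise easier to process?

We study two versions of this restriction. In a \emph{parity experiment}, the decision maker sees many binary readings. Each depends linearly on at most three latent bits, is shifted by the state, and is flipped independently with a known probability. In an \emph{additive experiment}, she sees one number, which is a state-dependent constant plus a weighted sum of independent binary shocks.

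The classical hardness proofs for probabilistic inference do not address ex ante performance in these models. They hide a hard problem in a particular signal realization, which may almost never occur. A decision maker who cares about her expected payoff can ignore such a realization. To defeat her, a reduction must make the \emph{typical} signal hard to interpret, although it controls only the coefficients and nature draws the noise.

Our first result (Theorem~\ref{thm:linear}) is such a reduction. It starts from any two distributions generated by \emph{shallow} circuits, meaning circuits of polylogarithmic depth. It produces a parity experiment that almost reveals the state when the two distributions are far apart. Yet any procedure that learns about the state from this experiment can be used to tell the two distributions apart. The reduction runs in quasi-polynomial time and uses no unproved assumption.

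Our second result (Theorem~\ref{thm:equiv}) identifies the complexity of linear signal processing. In quasi-polynomial time, the following tasks are either all possible or all impossible: beating the no-information benchmark on parity experiments; beating it on additive experiments; decoding binary linear codes from random errors; inverting every shallow circuit; and acting almost optimally on every shallow experiment in every finite decision problem. Thus the approximation threshold of \citet{Liu2026} holds within each linear class, unless integers can be factored in quasi-polynomial time (Corollary~\ref{cor:factor}). If one-way functions of small depth resist quasi-polynomial attacks, there is even a single explicit sequence of linear experiments that reveal the state and are useless to every bounded decision maker (Corollary~\ref{cor:explicit}).

In summary, linearity and independence remove none of the difficulty present in shallow experiments. In the language of computer science, decoding a given linear code from random errors is a complete problem for cryptography of small depth.

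\paragraph{Related Literature.}
We use the framework of \citet{Liu2026}. \citet{Cooper1990} and \citet{DagumLuby1993} prove that inference in Bayesian networks is hard on worst-case evidence, and \citet{BMT1978} prove that decoding linear codes is $\mathsf{NP}$-hard on worst-case received words. For typical evidence, the link between inference and one-way functions is due to \citet{IL1989}. The equivalence of the last two statements in Theorem~\ref{thm:equiv} follows from their work and that of \citet{HILL1999} and \citet{HRV2013}. Our contribution is to add the three linear problems.

Hardness of decoding under random noise is usually assumed directly, as the learning parity with noise conjecture \citep{BFKL1993}. \citet{BLVW2019}, \citet{YuZhang2021}, \citet{AGNTV2026}, and \citet{GV2026} derive versions of that conjecture from other hardness assumptions about codes. In particular, \citet{AGNTV2026} take the hardness of decoding a worst-case code from random noise as part of their hypothesis. Additive experiments are similarly related to the subset sum assumption \citep{IN1996}. By contrast, we start from an arbitrary shallow one-way function. We know of no earlier reduction from such a function, or from factoring, to binary decoding with independent errors. Our codes are designed, so the result does not establish the conjecture for random codes.

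The closest completeness results concern nonlinear maps. \citet{AIK2006} show that one-way functions of logarithmic depth can be replaced by maps of degree three, and \citet{DGRV2011} prove a corresponding result for comparing entropies. \citet{Levin2003} discusses the search for natural complete one-way functions. We reach degree one by using biased bits.

Several ingredients of the proof have earlier sources. Lemma~\ref{lem:pair} is an additive randomized encoding in the sense of \citet{HIKR2023}. \citet{BEGI2025} proved that statistically secure encodings of this kind exist, and the step from one-sided to full privacy follows \citet{BEG2025}. We include a proof because we need some additional properties. Protection against a few exposed shares follows \citet{ISW2003}. \citet{AIKNPPR2020} use the fluctuations of a count, with secret sharing, to turn many small random events into one large one; Lemma~\ref{lem:activation} uses the same principle. Lemma~\ref{lem:slice} uses the slice argument of \citet{Berkowitz1982}, which \citet{GI2012} applied to one-way functions.

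\section{Model}

A decision environment consists of finite sets $\Theta$ and $A$ of states and actions, a rational full-support prior $\mu_0$, and a utility function $u:A\times\Theta\to\mathbb Q_{>0}$. It is held fixed. An experiment is given by a sampler $q$, a Boolean circuit of fan-in two that maps the state and fair random bits to a signal $s$. A selector $\alpha$ maps the description of $q$, the signal, and a random tape $R$ to an action.

Let $\VAL_{\alpha_R}(q)$ be the selector's expected payoff when its tape is fixed at $R$, and let $\OPT(q)$ be the Bayes-optimal expected payoff. The two benchmarks and their ratio are
\[
\VNI:=\max_{a}\sum_\theta\mu_0(\theta)u(a,\theta),\qquad
\VFI:=\sum_\theta\mu_0(\theta)\max_a u(a,\theta),\qquad
\gEA:=\frac{\VNI}{\VFI}.
\]
We have $\gEA<1$ exactly when no action is optimal in every state. Following \citet{Liu2026}, we call $\alpha$ a \emph{$(c,\delta)$-PAC selector} on a class of experiments if every $q$ in the class satisfies
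\[
\Pr_R\bigl[\VAL_{\alpha_R}(q)\ge c\,\OPT(q)\bigr]\ge1-\delta .
\]

Logarithms are in base two. A quantity is \emph{quasi-polynomial} in $n$ if it is at most $2^{(\log n)^{O(1)}}$. A randomized algorithm is \emph{feasible} if it runs in quasi-polynomial time. Lower bounds against feasible selectors therefore apply to polynomial-time selectors as well. A circuit of description length $n$ is \emph{$k$-shallow} if its depth is at most $(\log n)^k$.

Fix an arbitrarily small rational $\zeta\in(0,1)$. A noise rate $p$ is \emph{admissible for $M$} if $p=2^{-j}$ for an integer $j$ with $2\le j\le(\log M)^\zeta$. In particular, $p\ge M^{-o(1)}$. In the next definition, $e_1,\dots,e_M$ are independent Bernoulli$(p)$ variables and $p$ is admissible for $M$.

\begin{definition}[Linear experiments]
A \emph{parity experiment} has signal
\[
s=v_\theta+Gx+e\in\F_2^M,
\]
where $x$ is a vector of unobserved fair bits and every row of $G$ has at most three ones. An \emph{additive experiment} has signal
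\[
s=a_\theta+\sum_{i=1}^M b_ie_i\in\mathbb Z,
\]
where $a_\theta$ and $b_i$ are nonnegative integers written in binary.
\end{definition}

The selector is given all the coefficients and the noise rate. Both kinds of experiments have samplers of logarithmic depth.

\section{Linearizing an Experiment}

\begin{theorem}\label{thm:linear}
Fix $k$. There is a deterministic quasi-polynomial-time algorithm with the following property. Its input is a pair of $k$-shallow circuits, of sufficiently large total length $n_0$, that sample distributions $P_0$ and $P_1$. Its output is a two-state parity experiment with signal distributions $L_0$ and $L_1$, a quasi-polynomial integer $m$, and a feasible algorithm $\Sim$, such that:
\begin{enumerate}
\item[(i)] if $\TV(P_0,P_1)\ge1/2$, then $\TV(L_0,L_1)\ge1-1/n_0$;
\item[(ii)] for each $\theta\in\{0,1\}$,
\[
\TV\bigl(\Sim(P_\theta^{\otimes m},P_{1-\theta}^{\otimes m}),\,L_\theta\bigr)\le1/n_0 .
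\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof Overview]
By a standard encoding, it suffices to imitate the observation $w+D(\rho)$. Here $w$ carries the state, $\rho$ is a hidden string of $n$ fair bits, and $D$ is a cubic polynomial map. We do so in four stages. Appendix~\ref{app:proofs} contains the full proof.

First, rare errors provide a little nonlinearity. If a block of noise contains exactly one error, its position is a random seed, and a linear map can send that position to any function of the seed. The block may also contain no error or several. By making many blocks check one another, we obtain an observation that is either uninformative or exactly of the desired form, up to a tiny relative error. Repetition gives a Poisson population of such observations, which we call agents. Since a block needs one position for each seed, an agent can hold only polylogarithmically many bits.

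Second, we let agents meet at hubs. Each visitor holds a private bit, and visitors with the same bit receive the same random mask. The observer learns which visitors agree, but not which bit they hold.

Third, we use hubs to create a hidden bit that polynomially many agents can use. Agents holding $0$ publish sparse linear equations in one set of masks, and agents holding $1$ publish equations in another. Each system is almost always either completely solvable or completely uninformative about the masks that other agents use. When exactly one system is solvable, it selects a bit. The observer can then read the reports of agents who hold the selected bit, without learning its value.

Fourth, we must use whichever hidden bits happen to be available. An agent can require that a bit be available, but cannot require that it be missing. When exactly $n$ bits are available, however, the rank of each can be certified by lower bounds alone. This event has probability of order $n^{-1/2}$, and on it the observer sees exactly $w+D(\rho)$. With fewer bits she sees nothing, and with more we let her see $w$. Finally, we divide the state into many secret shares. The threshold is chosen so that the shares she sees directly are too few, while these together with the encoded shares are enough.
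\end{proof}

Part (ii) says that the linear experiment is an efficiently computable garbling of samples from the original distributions. Part (i) says that this garbling retains the state. One consequence concerns the problem of valuing information before it is acquired.

\begin{corollary}\label{cor:value}
Statistical Difference for $k$-shallow circuits reduces, in deterministic quasi-polynomial time, to deciding whether a two-state parity experiment satisfies $\TV(L_0,L_1)\ge1-o(1)$ or $\TV(L_0,L_1)\le o(1)$.
\end{corollary}

Thus it is as hard to tell a nearly worthless linear experiment from a nearly perfect one as it is to make this distinction for any shallow experiment.

\section{Selectors for Linear Experiments}

\begin{theorem}\label{thm:equiv}
Fix a decision environment, a factor $c$ with $\gEA<c<1$, and $\delta\in(0,1)$. The following statements are equivalent.
\begin{enumerate}
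\item[(a)] There is a feasible $(c,\delta)$-PAC selector on parity experiments.
\item[(b)] There is a feasible $(c,\delta)$-PAC selector on additive experiments.
\item[(c)] There is a feasible algorithm that decodes every binary linear code from random errors, in the following sense. It is given a binary matrix $H$ with $M$ columns, an admissible $p$, and $He$, where $e\sim\mathrm{Bernoulli}(p)^{M}$. With probability at least $1-M^{-2}$, it finds $e'$ with $He'=He$ and Hamming weight $|e'|\le|e|$.
\item[(d)] For every $k$, there is a feasible algorithm that, given any $k$-shallow circuit $f$ and $f(x)$ for uniform $x$, finds a preimage with probability at least $1/2$.
\item[(e)] For every decision environment, every $k$, and all $c',\delta'\in(0,1)$, there is a feasible $(c',\delta')$-PAC selector on all $k$-shallow samplers.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof Overview]
Statement (d) permits approximate sampling from posteriors, which gives (c) and (e). Statement (e) contains (a) and (b) as special cases.

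For the other direction, take a shallow circuit $f$ and build a candidate pseudorandom generator from it. Apply Theorem~\ref{thm:linear} to the generator's output distribution and the uniform distribution. The resulting linear experiment almost reveals the state. A selector whose guarantee exceeds $\gEA$ must therefore respond to the state. By part (ii), it distinguishes the generator from uniform, and this allows us to invert $f$. A decoder can play the same role, because adding random equations lets it estimate which state accounts for most of the likelihood.
\end{proof}

Theorem~\ref{thm:equiv} turns a very weak ability into a very strong one. Statement (a) concerns one decision problem, one class of signals, and an arbitrarily small fixed gain over the benchmark. Statement (e) concerns all finite decision problems, all shallow signals, and nearly optimal play. Since modular squaring is shallow, we obtain a threshold under a familiar worst-case assumption.

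\begin{corollary}\label{cor:factor}
Suppose that no feasible algorithm factors all integers. Fix $c\in(0,1]$ and $\delta\in(0,1)$. A feasible $(c,\delta)$-PAC selector on parity experiments exists if and only if $c\le\gEA$, and the same holds for additive experiments. Moreover, no feasible algorithm decodes in the sense of Theorem~\ref{thm:equiv}(c).
\end{corollary}

One might hope that a decision maker who faces the same experiment for a long time could prepare a rule tailored to it. Under a cryptographic assumption, such preparation does not help.

\begin{corollary}\label{cor:explicit}
Suppose that some polynomial-time constructible family of $k$-shallow circuits is one-way against quasi-polynomial-size circuits. Then there is a sequence of two-state parity experiments, constructible in quasi-polynomial time, for which $\TV(L_0,L_1)\to1$, while every family of quasi-polynomial-size circuits guesses a uniform state with probability at most $1/2+o(1)$.
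\end{corollary}

\section{Discussions}

\subsection{Sources of hardness}

\citet{Liu2026} traces the difficulty of PAC selection to large signal support. Our results show how little else is required. Given the latent bits and the state, the readings of a parity experiment are independent, and their likelihood is an explicit product. Without noise, Gaussian elimination would find the posterior. With noise, finding a useful action is as hard as any shallow inference problem.

Additive experiments give a related lesson about aggregation. A decision maker who saw the individual shocks could simply subtract them. One who sees only their weighted sum may lose almost no information in the statistical sense and still be unable to use any of it. The scalar signal in our construction has many digits. These digits are overlapping counts of shocks, so the same conclusion holds for a vector of counts with small integer loadings.

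\subsection{Scope of the results}

\paragraph{Running time and depth.}
The reduction is quasi-polynomial. We do not prove that a polynomial-time selector for linear experiments gives a polynomial-time selector for shallow ones. The restriction on depth has a different status. Linear experiments are themselves shallow, so removing it would show that hard-to-invert circuits can always be replaced by shallow ones. That is a separate open problem.

\paragraph{Noise and design.}
Our hard experiments have $M^{1-o(1)}$ errors among $M$ readings, but the error rate tends to zero. The proof does not cover a fixed rate. It also chooses the coefficients with care. The results are worst-case over experiments and typical over signals, and they do not say that a randomly chosen linear experiment is hard.

\section{Conclusions}

Linear signals with independent binary noise are complete, under quasi-polynomial reductions, for ex ante Bayesian choice from shallow experiments. A bounded decision maker can beat the no-information benchmark on all of them exactly when she can invert all shallow circuits. The same condition governs the decoding of linear codes from random errors.

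A structural explanation of tractable Bayesian choice must therefore use more than linearity, independence, and three latent variables per reading. Three cases remain open: a fixed noise rate, additive experiments with fair shocks, and parity experiments with two latent variables per reading.

\appendix
\section{Omitted Proofs}\label{app:proofs}

\subsection{Conventions}

Arithmetic on bits is over $\F_2$. To \emph{split} a vector into shares is to draw the shares uniformly subject to their sum being that vector. We use the bounds $\Pr[\Poi(\lambda)\ge T]\le2^{-T}$ for $T\ge6\lambda$, and $\Pr[\Poi(\lambda)=j]\le\lambda^{-1/2}$.

A \emph{channel} maps an input $w$ to a random output seen by an observer. A channel $\Phi$ \emph{emulates} a channel $\Psi$ with error $\varepsilon$ if there are randomized maps $\Dec$ and $\Sim$ such that, for every $w$,
\[
\TV\bigl(\Dec(\Phi(w)),\Psi(w)\bigr)\le\varepsilon,
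\qquad
\TV\bigl(\Sim(\Psi(w)),\Phi(w)\bigr)\le\varepsilon .
\]
The decoder may be inefficient. Every simulator below is explicit and runs within the time bound of its construction. Real parameters are computed, and Poisson and binomial variables are sampled, precisely enough that rounding can be ignored. Errors add when emulations are chained. They also add when independent channels are replaced inside a larger one, even if their inputs depend on hidden random variables.

A \emph{Poisson channel} has the form
\[
w\longmapsto Cw+Gx+\sum_jN_jz_j,
\]
where $x$ is uniform, the $z_j$ are fixed binary vectors, and the $N_j$ are independent Poisson variables. Its size is the maximum of its dimensions, its number of terms, and its rates. Independent Poisson channels, fed with linear functions of $w$ and of hidden fair bits, together form a Poisson channel. If a random vector is generated from $s$ fair bits, then the sum of $\Poi(\lambda)$ independent copies has the form $\sum_jN_jz_j$, with $2^s$ terms.

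Identify $\F_2^s$ with the field $V=\F_{2^s}$. A \emph{seal} of $v\in V$ is the triple $(\alpha,\beta,\alpha\beta+v)$, where the \emph{label} $(\alpha,\beta)$ is fresh and uniform. One seal determines $v$. In contrast,
\begin{equation}\label{eq:seal}
\text{a sum of two or more seals is within $2^{-2s}$ of uniform on $V^3$.}
\end{equation}
Indeed, if two labels sum to $(a,b)\ne0$, their products sum to $\alpha b+a\beta+ab$, which is uniform. Adding further independent terms cannot increase the distance from uniform.

\subsection{Two-party encodings}

\begin{lemma}\label{lem:pair}
Given $\ell,m,k$, one can construct in time $\mathrm{poly}(\ell,m,k)$ randomized encodings $\eA(x)$ of vectors $x\in\F_2^\ell$ and $\eB(F)$ of affine maps $F:\F_2^\ell\to\F_2^m$ with the following properties. Each is a polynomial map of degree at most three in its input and its own fair bits. The sum $\eA(x)+\eB(F)$ emulates $F(x)$ with error $2^{-k}$. Each of $\eA(x)+\eA(x')$ and $\eB(F)+\eB(F')$ is within $2^{-k}$ of the uniform distribution on a fixed subspace.
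\end{lemma}

\begin{proof}
Call the holder of $x$ the chooser and the holder of $F$ the sender. Each writes a vector, and the observer sees the sum. Let $k'=k+O(\log(\ell mk+1))$ be large enough to absorb the union bounds below.

A \emph{flag} is a block of $k'$ coordinates with one condition for each party. A party writes zero if its condition holds and a uniform string otherwise. The flag is \emph{raised} if both conditions hold. The sum is zero if the flag is raised and uniform if it is not. It therefore emulates that one bit with error $2^{-k'}$.

\step{Step 1: Transfer one of two bits.}
Suppose that the chooser has a bit $x$ and the sender has bits $m_0,m_1$. The sender draws a fair bit $b_0$ and sets $b_1=b_0+1$. One coordinate reveals $x+b_0$. The parties then run two independent trials, the first with $b=b_0$ and the second with $b=b_1$.

A trial has two coordinates $y_0,y_1$. The chooser writes $0$ in $y_x$ and a fair bit $r$ in $y_{x+1}$. The sender writes $m_b$ in $y_b$ and a fair bit $r'$ in $y_{b+1}$. There is also a flag for each $(\beta,\sigma)\in\F_2^2$, with conditions
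\[
(x,r)=(\beta,\sigma)\qquad\text{and}\qquad(b,\ r'+m_\beta)=(\beta,\ \sigma+1).
\]

In the trial with $b\ne x$, both coordinates are uniform and no flag is raised. In the trial with $b=x$, we have $y_x=m_x$ and $y_{x+1}=r+r'$. With probability $1/2$, both equal $m_x$ and no flag is raised. Otherwise they differ, and exactly the flag $(x,r)$ is raised, where $r$ is uniform. The uniform bit $x+b_0$ tells the observer which trial is which. Hence her view is equivalent to seeing $m_x$ and, with independent probability $1/2$, also $x$.

\step{Step 2: Evaluate an affine map.}
Treat the output bits independently, and let $F(x)=v_0+\sum_iv_ix_i$. The chooser splits each $x_i$ into $k'$ shares $x_{ij}$. The sender splits $v_0$ into $\ell k'$ shares $w_{ij}$. For each $(i,j)$, run Step 1 with choice $x_{ij}$ and messages $m_\beta=\beta v_i+w_{ij}$.

Conditional on the chooser's shares, the transferred bits are uniform subject to summing to $F(x)$. Except with probability $\ell2^{-k'}$, every $x_i$ has an unrevealed share, and then the revealed shares are uniform. This gives the emulation. Each written coordinate has degree at most three.

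\step{Step 3: Seal the messages.}
Each party seals its vector. The two labels occupy separate coordinates, and the third components share a block. From the sum of a chooser's and a sender's encoding, the observer reads both labels and recovers the sum of the original vectors. For two encodings from the same side, apply \eqref{eq:seal}.
\end{proof}

\subsection{From noise to agents}

\begin{lemma}\label{lem:rare}
Fix $d\ge2$. Let $D:\F_2^r\to\F_2^m$ have degree at most $d$, and let $t\ge2$. In time $2^{\mathrm{poly}(r,m,t)}$, one can construct a number $\phi\in[2^{-\mathrm{poly}(r,m,t)},2^{-t}]$ and a Poisson channel that emulates, with error $2^{1-t}\phi$, the following channel: output $w+D(\rho)$ for uniform $\rho$ with probability $\phi$, and output $\bot$ otherwise.
\end{lemma}

\begin{proof}
\textbf{Step 1: Construct the channel.}
Write each $\rho_i$ as a sum of $dt+1$ variables, called \emph{pieces}. Denote the pieces by $(z_j)_{j\in Z}$. A \emph{role} is a $d$-element subset of $Z$, and $K$ is the number of roles. Every piece belongs to at least $|Z|-1>t$ roles. By assigning each monomial to a role that contains its variables, we can write
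\[
D(\rho)=\sum_TD_T(z_T).
\]

A \emph{message} for role $T$ is generated from its own uniform copy $z^T\in\F_2^T$ of the role's pieces. All messages lie in one space $V$. This space consists of a main block $\F_2^m$, a tag block of $k$ coordinates that is always zero, and one \emph{check} block for each triple $(T,T',j)$ with $T<T'$ in a fixed order and $j\in T\cap T'$. We choose $k$ at the end.

For such a check, the message of $T$ draws uniform $\kappa,\kappa'\in\F_2^m$ and writes $\eB(F)$, where
\[
F(y)=\bigl(y+z^T_j,\ \kappa+(y+z^T_j)\kappa'\bigr).
\]
The message of $T'$ writes $\eA(z^{T'}_j)$, and other roles write zero. The encodings are those of Lemma~\ref{lem:pair}, with parameter $k$. In the main block, the message of $T$ writes $D_T(z^T)$ plus all the keys $\kappa$ that it drew.

Each message is sealed. Its label is placed in coordinates reserved for its role, and its third component is placed in a copy of $V$ common to all roles. Each role independently sends $\Poi(\lambda)$ sealed messages, where $\lambda=2^{d+1}K$. The channel outputs the sum of all of them, with $w$ added to the main block. This is a Poisson channel.

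\step{Step 2: Pass to an ideal transcript.}
Let $I$ be the set of \emph{absent} roles, those that send no message. A \emph{collision} occurs if some role sends at least two. The observed label of a role is zero if the role is absent and uniform otherwise. The observer can subtract the products of all observed labels from the common block. Without a collision, what remains is the sum of the messages and $w$. With a collision, it is nearly uniform and independent of the labels, by \eqref{eq:seal}. Up to error $O(K2^{-k})$, the labels identify $I$ and the tag detects a collision.

Suppose there is no collision. A check between two present roles emulates $F(z_j^{T'})$. A check with only one present role emulates that role's entire input to the check, namely $z_j^{T'}$ or $(z_j^T,\kappa,\kappa')$. Indeed, the decoder can add encodings of its own for the missing side, and the values $F(0),F(1)$ determine $(z_j^T,\kappa,\kappa')$.

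Thus, with error $O(dK^22^{-k})$, the channel emulates the following ideal transcript. It shows $I$ and whether a collision occurred. If none did, it also shows the check values just described and the main block.

\step{Step 3: Analyze the transcript.}
Say that the present roles \emph{agree} if their copies of every piece coincide. There are three cases, and the observer can tell them apart.

\emph{Case 1: There is a collision or a disagreement.} The transcript does not depend on $w$. For a disagreement, a failed check shows only $\kappa+\kappa'$. Its key $\kappa$ therefore makes the main block uniform and independent of everything else.

\emph{Case 2: There is no collision, the roles agree, and $|I|\le t$.} Every piece has a present holder, and the common values $z_j$ are independent fair bits. They define a uniform $\rho$. The checks show the keys $\kappa$ of all present roles, some of the independent strings $\kappa'$, and exactly those pieces that belong to absent roles. There are at most $dt$ such pieces, so all of these data are independent of $\rho$. The main block equals
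\[
w+D(\rho)+\sum_{T\in I}D_T(z_T)+\sum\kappa .
\]
The last two sums are known to the observer. The transcript is therefore equivalent to $w+D(\rho)$ together with independent data.

\emph{Case 3: There is no collision, the roles agree, and $|I|>t$.} We count this case as an error.

\step{Step 4: Compare the probabilities.}
Let $a_I$ be the probability of agreement given $I$ and no collision. Removing a role deletes $d$ copies of pieces, so $a_I\le2^{d|I|}a_\emptyset$. Also $a_\emptyset\ge2^{-dK}$. The probability of Case 2 is
\[
\phi:=\sum_{|I|\le t}e^{-\lambda K}\lambda^{K-|I|}a_I\ \ge\ \phi_0:=e^{-\lambda K}\lambda^Ka_\emptyset .
\]
The probability of Case 3 is at most
\[
\phi_0\sum_{i>t}\Bigl(\frac{2^dK}{\lambda}\Bigr)^i=2^{-t}\phi_0 .
\]
Since $d$ is fixed, $K=\mathrm{poly}(r,t)$ and $\phi\ge2^{-\mathrm{poly}(r,t)}$. Moreover, $\phi\le(1+\lambda)e^{-\lambda}\le2^{-t}$.

None of these probabilities depends on $k$. We may thus choose $k=\mathrm{poly}(r,t)$ so that the error in Step 2 is at most $2^{-t}\phi$. On $\bot$, the simulator samples Case 1. On $y$, it samples Case 2 and substitutes $y$ for $w+D(\rho)$. Rejection sampling does this within the stated time.
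\end{proof}

A \emph{population} is a channel with input $w$, a hidden uniform vector $x$, and a list of types. Type $\tau$ has a rate $\nu_\tau$, a linear map $L_\tau$, and a polynomial map $D_\tau$. Independently for each type, there are $\Poi(\nu_\tau)$ \emph{agents}. Each agent draws its own uniform seed $\rho$ and reports its type and
\[
L_\tau(w,x)+D_\tau(\rho).
\]
The \emph{degree} of the population is the largest degree of a map $D_\tau$. It has \emph{width} $S$ if each $D_\tau$ has at most $S$ inputs and outputs, and the number of types, the rates, and the length of $(w,x)$ are at most $2^S$.

\begin{lemma}\label{lem:population}
A population of fixed degree and width $S\ge2$ is emulated with error $2^{-S}$ by a Poisson channel constructible in time $2^{\mathrm{poly}(S)}$.
\end{lemma}

\begin{proof}
For each type, apply Lemma~\ref{lem:rare} to $D_\tau$ with $t=4S$. Feed $L_\tau(w,x)$ to $\lfloor\nu_\tau/\phi\rfloor$ independent copies of the resulting channel. In the ideal copies, the successes occupy uniformly random positions, and their number is within $(\nu_\tau+1)\phi$ of $\Poi(\nu_\tau)$ in total variation. The error for this type is at most $2^{1-t}\nu_\tau+(\nu_\tau+1)\phi\le2^{S+2-t}$. Now sum over the types.
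\end{proof}

\subsection{Hubs}

A \emph{population with hubs} has, in addition, a set of hubs. Each hub $h$ has two hidden fair bits $H(h,0)$ and $H(h,1)$. Each type visits a fixed set of hubs. At each visit, the agent submits two specified coordinates $(a,o)$ of its seed. The observer sees $o+H(h,a)$ for every visit, and $a+a'$ for every two visitors to the same hub. For width $S$, we also require that there be at most $2^S$ hubs, that each type visit at most $S$, and that each hub have at most $S$ visitors in expectation.

\begin{lemma}\label{lem:hubs}
For large $S$, a population with hubs of width $S$ and degree three is emulated with error $2^{-S}$ by a population without hubs of width $\mathrm{poly}(S)$ and degree six. The latter is constructible in time $2^{\mathrm{poly}(S)}$.
\end{lemma}

\begin{proof}
Set $t=6S$. We treat one hub with error $\mathrm{poly}(t)2^{-t}$, and then take a union bound. Except with probability $2^{-t}$, the hub has at most $t$ visitors. Condition on the visitors and on their submissions $(a_i,o_i)$.

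The hub's output is equivalent to the list
\[
g_{ij}=\bigl(a_i+a_j,\ (1+a_i+a_j)(o_i+o_j)\bigr),\qquad i\ne j .
\]
Indeed, this list partitions the visitors by their bits $a_i$ and gives the $o_i$ in each class up to a common shift. We can write $g_{ij}=M^iv^j$, where
\[
M^i=\begin{pmatrix}a_i&1&0&0\\(1+a_i)o_i&o_i&1+a_i&1\end{pmatrix},
\qquad v^j=(1,a_j,o_j,a_jo_j)^\top .
\]

\step{Step 1: Describe the new reports.}
Visitor $i$ draws a public uniform name $\iota_i\in\F_2^{2t}$. Privately, it splits $M^i$ into $t+1$ shares $M^i_\alpha$ and $v^i$ into $t+1$ shares $v^i_\beta$. It also splits the zero $2\times2t$ matrix into $(t+1)^2$ shares $R^i_{\alpha\beta}$. Define
\[
F^i_{\alpha\beta}(v,\iota)=M^i_\alpha v+R^i_{\alpha\beta}\iota,
\qquad\text{so that}\qquad
\sum_{\alpha,\beta}F^i_{\alpha\beta}(v^j_\beta,\iota_j)=g_{ij}.
\]

Let $\pi=t^{-8}$. For each $(\alpha,\beta)$, create $2t/\pi^2$ \emph{slots}, each with its own uniform pad, which we append to $x$. At each slot, the visitor makes an independent public choice. With probability $\pi$, it reports the pad plus $\eA(v^i_\beta,\iota_i)$. With probability $\pi$, it reports the pad plus $\eB(F^i_{\alpha\beta})$. Otherwise it reports nothing there. The encodings use fresh randomness and have error $2^{-t}$.

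We make the names and public choices at all visited hubs part of the type, and divide the rates accordingly. By Poisson splitting, the result is a population of width $\mathrm{poly}(S)$ and degree at most six.

\step{Step 2: Identify a good event.}
Call a slot \emph{crowded} if at least three visitors use it. Except with probability $\mathrm{poly}(t)2^{-t}$, the following three statements hold.

First, the names are linearly independent. Second, for every $i\ne j$ and every $(\alpha,\beta)$, some slot is used only by $i$ with $\eB$ and $j$ with $\eA$. This is because each slot has that property with probability at least $\pi^2/2$. Third, at most $t$ slots are crowded. Indeed, slots are independent, and the expected number of crowded ones is at most
\[
(t+1)^2\,\frac{2t}{\pi^2}\,(2\pi t)^3\le\frac12 .
\]
A union bound over sets of $t+1$ slots gives a failure probability of at most $2^{-t-1}$.

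\step{Step 3: Decode and simulate.}
On the good event, the decoder adds the two reports in each required slot. This cancels the pad and yields $F^i_{\alpha\beta}(v^j_\beta,\iota_j)$. Summing gives $g_{ij}$.

For the simulation, let $J$ be the set of pairs $(\alpha,\beta)$ that have a crowded slot. Since $|J|\le t$, the distinct shares among $M^i_\alpha$, $v^i_\beta$, and $R^i_{\alpha\beta}$, for all $i$ and $(\alpha,\beta)\in J$, are independent and uniform. The simulator draws them and generates all slots with $(\alpha,\beta)\in J$ as prescribed.

Now condition on these shares and on all remaining shares of the $M^i$ and $v^i$. For each $i$, the remaining matrices $R^i_{\alpha\beta}$ are uniform subject to their sum. The map $R\mapsto(R\iota_j)_{j\ne i}$ is onto, because the names are independent. Hence the values $F^i_{\alpha\beta}(v^j_\beta,\iota_j)$ with $(\alpha,\beta)\notin J$ are uniform, subject only to the total for each $(i,j)$ being $g_{ij}$. The simulator can therefore sample them.

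Each remaining slot has at most two reports. One report is uniform because of the pad. Two reports are uniform subject to their sum, which Lemma~\ref{lem:pair} simulates, whether the two come from the same side or from opposite sides.
\end{proof}

\subsection{Hidden bits shared by many agents}

In this subsection, $n$ is large and $t=\lceil\log^2n\rceil$. A probability is \emph{negligible} if it is $n^{-\omega(1)}$.

\begin{lemma}\label{lem:rank}
Let $n\le N\le\mathrm{poly}(n)$. Draw independent vectors in $\F_2^N$ with independent Bernoulli$(t/N)$ coordinates. Except with negligible probability, the first $N-t$ are linearly independent and the first $N+t$ span $\F_2^N$.
\end{lemma}

\begin{proof}
Both claims say that a random $m\times(m-t)$ matrix has trivial kernel, where $m\in\{N,N+t\}$. Put $\gamma=t/N$. A fixed vector of weight $j$ lies in the kernel with probability
\[
\Bigl(\frac{1+(1-2\gamma)^j}{2}\Bigr)^m\le\Bigl(\frac{1+e^{-2\gamma j}}{2}\Bigr)^m .
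\]
For $j\le1/\gamma$, the base is at most $e^{-\gamma j/2}$, and these vectors contribute at most $\sum_{j\ge1}(me^{-t/2})^j$. For $1/\gamma<j\le m/10$, the base is at most $0.57$, and there are at most $2^{0.47m}$ vectors. They contribute at most $0.8^m$. For $j>m/10$, we have $e^{-2\gamma j}\le e^{-t/5}\le1/m$, so the contribution is at most $e2^{-t}$. All three bounds are negligible.
\end{proof}

An \emph{activation channel} has input $w$, a hidden uniform vector $x$, and $B=n^7$ blocks. Each block is independently \emph{active} with probability $n/B$, and an active block $i$ carries a hidden fair bit $\rho_i$. A \emph{gate} consists of a set $\Gamma$ of at most three blocks, a linear form $L$, and a function $g:\F_2^\Gamma\to\F_2$. The observer sees the active set. For each gate whose blocks are all active, she also sees
\[
L(w,x)+g(\rho_\Gamma).
\]

\begin{lemma}\label{lem:activation}
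Consider an activation channel in which the number of gates and the length of $(w,x)$ are $\mathrm{poly}(n)$. It is emulated with error $O(n^{-5})$ by a population with hubs of degree three and width $(\log n)^{O(1)}$, constructible in quasi-polynomial time.
\end{lemma}

\begin{proof}
Let $Q\ge1$ be the number of gates, and put $K=48tQ$. Choose $N=\mathrm{poly}(n)$ with $B(K+t)/\sqrt N\le n^{-5}$. Let $\pi\le1/2$ solve $2\pi(1-\pi)=n/B$. By continuity, there is $\Lambda\in[N/2,2N]$ with $\Pr[\Poi(\Lambda)\ge N]=\pi$.

\step{Step 1: Define the agents.}
Give each block $i$ a hidden fair bit $X_i$ and $N$ hubs of its own. Let $H_{i,a}\in\F_2^N$ be the vector of the bits $H(h,a)$ at these hubs.

Each gate $(\Gamma,L,g)$ has \emph{gate agents} of total rate $8t$. Such an agent privately draws a uniform $a\in\F_2^\Gamma$. For each $i\in\Gamma$, it publicly draws $\xi_i\in\F_2^N$ as in Lemma~\ref{lem:rank}; these vectors are part of its type. It visits the hubs of block $i$ in the support of $\xi_i$, and submits $(a_i,o_h)$ with a fresh fair bit $o_h$ at each. It reports
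\[
\sigma=a+X_\Gamma\qquad\text{and}\qquad L(w,x)+g(a)+\sum_ho_h .
\]
Each block $i$ also has \emph{key agents} of total rate $2\Lambda$. They have separate types but behave in the same way, with $\Gamma=\{i\}$, $L=0$, and $g=0$.

Types in which some $\xi_i$ has weight above $6t$ have negligible total rate. We delete them, and ignore this change in the analysis. There remain $2^{O(t\log n)}$ types. A hub has at most $(t/N)(2\Lambda+8tQ)\le5t$ expected visitors. Hence the width is polylogarithmic.

\step{Step 2: Change variables.}
The differences $a+a'$ shown at a hub are already determined by the reported values $\sigma$. The bits $o_h+H(h,a_i)$ are independent and uniform, and the observer can add them to the agent's last reported bit. Define
\[
Y_{i,\sigma}:=H_{i,\sigma+X_i},\qquad\sigma\in\F_2 .
\]
Apart from independent uniform bits, an agent thus shows its type, its value $\sigma$, and
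\begin{equation}\label{eq:agent}
L(w,x)+g(\sigma+X_\Gamma)+\sum_{i\in\Gamma}\langle\xi_i,Y_{i,\sigma_i}\rangle .
\end{equation}
The values $\sigma$ of the agents, the vectors $Y_{i,\sigma}$, and the bits $X_i$ are all uniform and mutually independent.

\step{Step 3: Identify a good event.}
Say that $(i,\sigma)$ is \emph{on} if at least $N$ key agents of block $i$ report $\sigma$, and \emph{off} otherwise. These $2B$ counts are independent $\Poi(\Lambda)$ variables, so each pair is on with probability $\pi$. Except with probability $O(n^{-5})$, all of the following hold.
\begin{enumerate}
\item No block has both pairs on. This fails with probability at most $B\pi^2\le n^{-5}$.
\item Every count differs from $N$ by at least $K+t$. This fails with probability $O(B(K+t)/\sqrt N)$.
\item There are at most $K$ gate agents, and every gate has an agent for each $\sigma\in\F_2^\Gamma$. This fails with negligible probability, since each $\sigma$ has rate at least $t$.
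\item If $(i,\sigma)$ is on, the vectors $\xi_i$ of its key agents span $\F_2^N$. If it is off, the vectors $\xi_i$ of all agents using $Y_{i,\sigma}$, including gate agents, are linearly independent. Given items 2 and 3, this follows from Lemma~\ref{lem:rank}.
\end{enumerate}
This event depends only on the types and the values $\sigma$.

\step{Step 4: Decode and simulate.}
Declare block $i$ active if exactly one pair $(i,\sigma_i^*)$ is on, and set $\rho_i=\sigma_i^*+X_i$. Blocks are independently active with probability $n/B$. The $\rho_i$ are fair bits, independent of the types and the values $\sigma$.

On the good event, the key agents determine $Y_{i,\sigma}$ for every pair that is on. For a gate whose blocks are active, the decoder takes an agent with $\sigma=\sigma^*_\Gamma$ and removes the masks in \eqref{eq:agent}. This leaves $L(w,x)+g(\rho_\Gamma)$.

By linear independence, the masks that come from off pairs are independent fair bits. Hence \eqref{eq:agent} is a fresh fair bit for every agent that uses an off pair. The simulator receives the active set and chooses each $\sigma_i^*$ uniformly. It samples the types and the values $\sigma$ conditional on exactly these pairs being on, and samples $Y_{i,\sigma_i^*}$. It computes \eqref{eq:agent} from the gate outputs for agents that use only on pairs, and uses fair bits for all other agents.
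\end{proof}

\begin{lemma}\label{lem:slice}
Let $D:\F_2^n\to\F_2^m$ have degree at most three, with $m\le n$. Let $\Psi_D$ be the channel that draws $J\sim\Bin(B,n/B)$, announces which of the following cases holds, and outputs
\[
\bot\ \text{ if }J<n,\qquad w+D(\rho)\ \text{ if }J=n,\qquad w\ \text{ if }J>n,
\]
where $\rho$ is uniform. A Poisson channel that emulates $\Psi_D$ with error $O(n^{-5})$ can be constructed in quasi-polynomial time.
\end{lemma}

\begin{proof}
We construct an activation channel of polynomial size that emulates $\Psi_D$ exactly. The claim then follows from Lemmas~\ref{lem:activation}, \ref{lem:hubs}, and~\ref{lem:population}, with widths taken to be at least $t$.

For a set $U$ of blocks and an integer $\tau\ge1$, a \emph{$(U,\tau)$-lock} is a fresh hidden fair bit shared among $U$ with threshold $\tau$ \citep{Shamir1979}. Specifically, it is the constant term of an otherwise uniform polynomial of degree less than $\tau$, over a field of characteristic two with more than $B$ elements. Each block in $U$ is assigned its own nonzero point and has gates, with $g=0$, that report the bits of the polynomial's value there. These bits are linear in hidden fair bits. If at least $\tau$ blocks of $U$ are active, the lock is \emph{open} and its bit is determined. Otherwise its bit is independent of the visible shares. A $(U,0)$-lock is the constant zero and is always open.

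Write each output coordinate as
\[
D_j(\rho)=\sum_{r}D_{j,r}(\rho_{r_1},\rho_{r_2},\rho_{r_3}),
\]
where $r$ ranges over triples $1\le r_1<r_2<r_3\le n$. Split $w_j$ into shares $w_{j,r}$. For every $j$, every $r$, and every three blocks $i_1<i_2<i_3$, create a gate that reports
\[
w_{j,r}+D_{j,r}(\rho_{i_1},\rho_{i_2},\rho_{i_3})
\]
plus six fresh locks. For each $\ell\in\{1,2,3\}$, one lock requires $r_\ell-1$ active blocks before $i_\ell$, and another requires $n-r_\ell$ active blocks after $i_\ell$. For each $j$, also create a gate with $\Gamma=\emptyset$ that reports $w_j$ plus a fresh lock requiring $n+1$ active blocks.

A report that contains a closed lock is a fresh fair bit. Let $J$ be the number of active blocks. If $J<n$, every report involving $w$ contains a closed lock, since $(r_\ell-1)+1+(n-r_\ell)=n$.

If $J=n$, a three-block gate reports with all its locks open exactly when $i_\ell$ is the $r_\ell$-th active block for each $\ell$. There is one such gate for every $(j,r)$. The unlocked values are uniform subject to summing, for each $j$, to $w_j+D_j(\rho)$. Here $\rho$ lists the bits of the active blocks in order.

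If $J>n$, the observer learns $w$, and a simulator that knows $w$ can generate everything. In each case, the simulator first draws the active set conditional on that case.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
\textbf{Step 1: Define the cubic map.}
Consider the map that takes a bit $b$ and a seed, and returns $n_0$ independent samples from $P_b$. It has polylogarithmic depth, so its output bits have formulas of quasi-polynomial size. Let $E$ be its cubic encoding from Fact~\ref{fact:encoding}. Let $D$ consist of $n_0$ independent copies of $(b,E)$, with $b$ uniform in each. Add unused variables so that the number $n$ of variables is at least the number of outputs. Then $n\ge n_0$, and $n$ is quasi-polynomial in $n_0$.

We use $\Psi_D$ only on inputs that add a string $\sigma\in\F_2^{n_0}$ to the bits $b$ and add zero to the encodings. Call the output \emph{encoded} if $J=n$ and \emph{plain} if $J>n$. Let $\beta$ and $\nu$ be the respective probabilities. The variable $J$ has mean and mode $n$, and variance at most $n$. By Chebyshev's inequality,
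\[
\beta\ge\frac{3/4}{4\sqrt n+1}\ge\frac1{7\sqrt n}.
\]

\step{Step 2: Share the state.}
Let $R=n^2$ and $\tau=\lfloor(\nu+\beta/2)R\rfloor$. Identify $\F_2^{n_0}$ with a field, which has more than $R$ elements for large $n_0$. Draw a uniform polynomial $f$ of degree at most $\tau$ with $f(0)=\theta$. Send its values at $R$ distinct nonzero points through independent copies of the Poisson channel of Lemma~\ref{lem:slice}. These values are linear in $\theta$ and hidden fair bits, so the result is a Poisson channel with input $\theta$.

With error $O(n^{-3})$, we may replace every copy by $\Psi_D$. By Hoeffding's inequality, except with probability $2e^{-R\beta^2/2}=e^{-\Omega(n)}$, at most $\tau$ outputs are plain and more than $\tau$ are plain or encoded. Assume this event.

Suppose that $\TV(P_0,P_1)\ge1/2$. Then $n_0$ samples from $P_b$ determine $b$ with error at most $e^{-n_0/8}$. Except with probability $Rn_0e^{-n_0/8}$, an unbounded observer recovers every encoded share. She then recovers $\theta$ by interpolation.

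For the simulation, first draw the pattern of cases. Choose a polynomial $Z$ of degree at most $\tau$ with $Z(0)=1$ that vanishes at the points whose outputs are plain. We can write $f=f_0+\theta Z$, where $f_0$ is uniform subject to $f_0(0)=0$. The simulator draws $f_0$, which gives all the plain shares.

Each bit of an encoded share has the form $y+\theta z$, with $y$ and $z$ known. The simulator must produce $b+y+\theta z$ and an encoding of $n_0$ samples from $P_b$, for uniform $b$. It draws a fair bit $b'$, implicitly sets $b=b'+\theta z$, and outputs $b'+y$. If $z=0$, it samples $P_{b'}$ itself. If $z=1$, it uses unused input samples, from $P_\theta$ when $b'=0$ and from $P_{1-\theta}$ when $b'=1$. It then applies the sampler in Fact~\ref{fact:encoding}. It needs at most $m=Rn_0^2$ samples of each kind.

\step{Step 3: Obtain a parity experiment.}
The channel has the form $\theta v+Gx+\sum_jN_jz_j$, with quasi-polynomial size $Q$. Let $p$ be the largest power of $1/2$ that is at most $1/(n^2Q)$. Put $\lambda_p=-\frac12\ln(1-2p)\in[p,2p]$. The parity of $\Poi(\lambda_p)$ is Bernoulli$(p)$. Round each rate down to a multiple of $\lambda_p$, at a total cost of at most $2n^{-2}$. The output becomes
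\[
Y=\theta v+Gx+Ce,
\]
where $e$ consists of at most $Q^2/p$ independent Bernoulli$(p)$ bits.

Introduce a new uniform vector $x'$. The pair $(\theta v+Gx+Cx',\ x'+e)$ is equivalent to $Y$. Its second component is uniform and independent of $Y$, and its first is $Y+C(x'+e)$. The second component already consists of noisy readings of single latent bits.

Each coordinate of the first component is a noiseless sum $y_1+\dots+y_\ell$, whose terms are latent bits or $\theta$. Using fresh latent bits $r_i$, replace it by
\[
y_1+r_1,\quad r_1+y_2+r_2,\quad\dots,\quad r_{\ell-1}+y_\ell .
\]
These values are uniform subject to having the original sum. Replace each of them by $2n+1$ readings with noise rate $p$. Majority voting recovers all the values except with negligible probability. Finally, append readings of pure noise until $\log M\ge(\log(1/p))^{1/\zeta}$. Then $p$ is admissible and $M$ is still quasi-polynomial.

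Each transformation has an efficient simulator. The errors in Steps 2 and 3 total $O(n_0^{-2})$, which proves (i) and (ii) for large $n_0$.
\end{proof}

By the hybrid argument in Appendix~\ref{app:prelim}, part (ii) has the following consequence:
\begin{equation}\label{eq:hybrid}
\text{a test for $(L_0,L_1)$ with advantage $\eta$ gives a test for $(P_0,P_1)$ with advantage }\frac{\eta-2/n_0}{2m}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
\textbf{Step 1: Statement (d) implies the others.}
For (c), apply Fact~\ref{fact:posterior} with error $M^{-2}$ to the shallow circuit that generates $e$ from fair bits and outputs $(He,|e|)$.

For (e), fix a small constant $\varepsilon>0$. Consider the shallow circuit that draws $\theta$ from a dyadic prior within $\varepsilon$ of $\mu_0$ and outputs the signal. Fact~\ref{fact:posterior} gives a sampler for $\theta$ given $s$ whose expected distance from the true posterior is $O(\varepsilon)$. The selector draws $\lceil\varepsilon^{-2}\rceil$ states from it and best responds to their empirical distribution. Thus
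\[
\mathbb E_R\bigl[\OPT(q)-\VAL_{\alpha_R}(q)\bigr]=O(\varepsilon),
\]
with a constant that depends only on the environment. The difference is nonnegative for every $R$, and $\OPT(q)\ge\VNI>0$. Markov's inequality gives (e) for small $\varepsilon$. Statements (a) and (b) follow from (e).

\step{Step 2: Reduce inversion to testing.}
Let $f$ be a shallow circuit, which we may assume to be large. Let $P_0$ be the output distribution of the generator in Fact~\ref{fact:prg}, and let $P_1$ be uniform. Since the generator lengthens its input, $\TV(P_0,P_1)\ge1/2$. Theorem~\ref{thm:linear} gives a parity experiment with $\TV(L_0,L_1)\ge1-o(1)$.

To prove (d), it suffices to produce a constant-size list of feasible tests which, with probability at least $3/4$, contains one with constant advantage on $(L_0,L_1)$. By \eqref{eq:hybrid} and Fact~\ref{fact:prg}, that test gives a feasible inverter with success probability $3/4$. We run the inverter for every test on the list and check the answers. The overall success probability is at least $9/16$.

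\step{Step 3: Statement (a) implies (d).}
We use the state encoding of \citet{Liu2026}. Assign distinct words $\kappa(\theta)\in\{0,1\}^\ell$ to the states, and let $q$ have signal distribution $\bigotimes_{j}L_{\kappa_j(\theta)}$. This is a parity experiment, and $\OPT(q)\ge\VFI-o(1)$. Put $\Delta=(c\VFI-\VNI)/2>0$. With probability at least $1-\delta$ over $R$,
\[
\VAL_{\alpha_R}(q)\ge\VNI+\Delta .
\]

If the same rule is instead fed the state-independent signal $L_0^{\otimes\ell}$, it earns at most $\VNI$. Hence, in some state $\theta$, its expected payoff changes by at least $\Delta$ between these two signal distributions. Change the $\ell$ components one at a time. At some position $j$, the payoff changes by at least $\Delta/\ell$.

The corresponding test inserts its sample at position $j$, generates the other components, and runs $\alpha_R$ to obtain an action $a$. It accepts with probability $u(a,\theta)/\max u$. This test has constant advantage. Our list contains these tests for all $(\theta,j)$ and for a sufficiently large constant number of independent tapes.

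\step{Step 4: Statement (b) implies (d).}
We first show that an additive experiment of polynomial size emulates any parity experiment with error $O(1/M)$. Let $H$ have at most $M$ rows and have the column space of $G$ as its kernel. The signal $s$ is equivalent to $Hs=Hv_\theta+He$, because $s$ is uniform given $Hs$.

Treat the entries of $H$ and $Hv_\theta$ as integers in $\{0,1\}$, and define the integer sums
\[
Z_j=(Hv_\theta)_j+\sum_iH_{ji}e_i+2B_j,
\]
where the $B_j\sim\Bin(M^7,p)$ are sums of fresh shocks. Then $Z_j=(Hs)_j+2(B_j+k_j)$, where $0\le k_j\le M$ and the $k_j$ are independent of the $B_j$.

A binomial distribution is unimodal, so a unit shift changes it, in total variation, by its largest point probability. Here that is $O((M^7p)^{-1/2})=O(M^{-3})$. Thus $Z$ is within $O(1/M)$ of $Hs+2B$, while $Z\bmod2=Hs$. Write the $Z_j$ as the digits of one integer in base $M+2M^7+2$. This is an additive experiment, and $p$ remains admissible.

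Apply this construction to $(L_0,L_1)$. Independent copies of the additive experiment can again be combined as digits. Step 3 therefore applies and gives tests for the additive pair. Composing them with the simulator gives tests for $(L_0,L_1)$.

\step{Step 5: Statement (c) implies (d).}
Take $n_0$ independent copies of $(L_0,L_1)$ with the same state. Write the resulting signal as $s=\theta v+Gx+e\in\F_2^M$. For uniform $\theta$, its Bayes error is $\varepsilon\le e^{-\Omega(n_0)}\le M^{-3}$. We will guess $\theta$ with probability at least $0.9$. This suffices for Step 2: the simulator's error is in fact $O(n_0^{-2})$ per copy, so \eqref{eq:hybrid} holds for the repeated experiment with $m$ replaced by $n_0m$ and $2/n_0$ replaced by $O(1/n_0)$.

Let $H$ have kernel spanned by $v$ and the columns of $G$. Call $e'$ an \emph{explanation} of $s$ if $He'=Hs$. Since $L_0\ne L_1$, the vector $v$ is not in the column space of $G$. Each explanation therefore determines a state. Its posterior probability $P(e'\mid s)$ is proportional to $(p/(1-p))^{|e'|}$.

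For each $j=0,\dots,M$, draw a uniform matrix $R_j\in\F_2^{j\times M}$ and a uniform $y_j\in\F_2^j$. Run the decoder on the system $He'=Hs$, $R_je'=y_j$. Among the outputs that solve their systems, choose one that maximizes the score $2^jP(e'\mid s)$, and guess its state. Comparing scores does not require the normalizing constant.

Let $S$ be the set of explanations with the same weight as the true $e$. Put
\[
j^*=\max\{0,\lfloor\log|S|\rfloor-10\},\qquad\chi=2^{-11}P(S\mid s).
\]
Suppose first that each $y_j$ were equal to $R_je$. Then all $M+1$ calls would succeed, except with probability $(M+1)/M^2$. Given $s$ and $|e|$, the vector $e$ is uniform on $S$. By the leftover hash lemma, $(R_{j^*},R_{j^*}e)$ is within $1/64$ of $(R_{j^*},y_{j^*})$. Hence, except with probability $1/64+o(1)$, the actual call at level $j^*$ returns a solution of weight at most $|e|$. Its score is at least $2^{j^*}P(e\mid s)\ge\chi$.

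Let $W$ be the set of explanations whose state differs from the Bayes guess, so that $\mathbb E[P(W\mid s)]=\varepsilon$. A fixed explanation solves the system at level $j$ with probability $2^{-j}$. If its score there is at least $\chi$, then $2^{-j}\le P(e'\mid s)/\chi$. The probability that some member of $W$ is returned with score at least $\chi$ is therefore at most
\[
(M+1)\,\mathbb E\Bigl[\frac{P(W\mid s)}{\chi}\Bigr]\le2^{11}(M+1)^2\varepsilon=o(1).
\]
Here we used $\mathbb E[1/P(S\mid s)\mid s]\le M+1$, which holds because there are only $M+1$ weights. Our guess thus equals the Bayes guess, and hence $\theta$, except with probability $1/64+o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:value}]
Given an instance of length $n$, apply the Polarization Lemma of \citet{SV2003}. It makes the distance either at least $1-2^{-n}$ or at most $2^{-n}$, and its direct-product and XOR constructions add only logarithmic depth. Now apply Theorem~\ref{thm:linear}. In the first case, use (i). In the second, (ii) gives $\TV(L_0,L_1)\le2/n_0+2m2^{-n}=o(1)$.
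\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
A prior-optimal action achieves every $c\le\gEA$. A selector with $c>\gEA$, or a decoder, gives statement (d) of Theorem~\ref{thm:equiv}; if $c=1$, first lower it slightly. We then use the argument of \citet{Rabin1979}.

Let $N$ be odd with at least two distinct prime factors. Invert the shallow map $x\mapsto x^2\bmod N$, where $x$ has $2\lceil\log N\rceil$ bits. If $x$ shares a proper factor with $N$, we are done. Otherwise, given its square, $x\bmod N$ is nearly uniform among at least four roots. The returned root $x'$ therefore makes $\gcd(x-x',N)$ a proper factor with constant probability. Repetition and recursion factor every integer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Apply Step 2 of the proof of Theorem~\ref{thm:equiv} to each circuit in the one-way family. Suppose that quasi-polynomial-size circuits had constant advantage on infinitely many of the resulting experiments. By \eqref{eq:hybrid} and Fact~\ref{fact:prg}, circuits of quasi-polynomial size would invert the family with probability $3/4$ at infinitely many lengths, a contradiction.
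\end{proof}

\section{Preliminaries}\label{app:prelim}

The \emph{advantage} of a test on $(P_0,P_1)$ is the absolute difference between its acceptance probabilities under the two distributions. Suppose that two product distributions differ in $r$ positions, each by exchanging $P_0$ and $P_1$. The \emph{hybrid argument} converts a test with advantage $\eta$ on the products into a test with advantage $\eta/r$ on $(P_0,P_1)$. It inserts its sample at a random position, fills earlier and later positions according to the two products, and negates the answer at positions where the exchange goes in the opposite direction.

The \emph{leftover hash lemma} \citep{HILL1999} says that if $e$ is uniform on $S\subseteq\F_2^M$ and $R$ is a uniform $j\times M$ matrix, then $(R,Re)$ is within $\frac12\sqrt{2^j/|S|}$ of uniform. \emph{Statistical Difference} asks whether two sampled distributions have total variation distance above $2/3$ or below $1/3$.

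We also use three published results. The last two are proved by uniform black-box reductions. Their constructions consist of parallel calls to the given function, universal hashing, and rearrangement of bits. They therefore apply when the circuit is part of the input, and they add only polylogarithmic depth.

\begin{fact}[\citealp{IK2002,AIK2006}]\label{fact:encoding}
Given formulas for the output bits of a function $f$, one can construct in polynomial time a polynomial map $\widehat f(x,r)$ of degree at most three over $\F_2$ with two properties. The value $\widehat f(x,r)$ determines $f(x)$. The distribution of $\widehat f(x,r)$ for uniform $r$ can be sampled in polynomial time from $f(x)$.
\end{fact}

\begin{fact}[\citealp{Yao1982,HILL1999,HRV2013}]\label{fact:prg}
Given a circuit $f$ of length $n$, one can construct in polynomial time a circuit, called the generator, that has more outputs than inputs and depth at most $\operatorname{depth}(f)+(\log n)^{O(1)}$. Given oracle access to any test that distinguishes its output from uniform with advantage at least $\eta$, one can invert $f$ on a uniform input with probability at least $3/4$, in time $\mathrm{poly}(n,1/\eta)$.
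\end{fact}

\begin{fact}[\citealp{Yao1982,IL1989}]\label{fact:posterior}
Suppose that statement (d) of Theorem~\ref{thm:equiv} holds, and fix $k$. There is an algorithm that takes a $k$-shallow circuit $f$ of length $n$, an error $\varepsilon$, and $y=f(x)$ for uniform $x$, and returns $x'$ such that $(x',y)$ is within $\varepsilon$ of $(x,y)$ in total variation. It runs in time quasi-polynomial in $n/\varepsilon$.
\end{fact}

\end{document}
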